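\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Lebesgue spectrum over skew-translations]{Lebesgue spectrum for suspension flows over skew-translations and time-changes of quasi-abelian filiform nilflows}
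\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectrum of suspension flows over ergodic skew-translations of $\T^d$ with a single Jordan block. We prove that every smooth roof function which is not cohomologous to a function of the first three coordinates gives countable Lebesgue spectrum. No arithmetic condition is needed. For real-analytic roof functions we obtain a dichotomy in every dimension $d\geq 2$: for almost every rotation number, either the roof is cohomologous to a constant or the spectrum is countable Lebesgue. The same results hold for time-changes of quasi-abelian filiform nilflows. For these flows they give a positive answer to a question of Avila, Forni and Ulcigrai (J.~Diff.~Geom., 2011).
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the spectral theory of parabolic flows which are not homogeneous. A flow has \emph{countable Lebesgue spectrum} if its Koopman group, restricted to functions of zero mean, is a sum of infinitely many copies of the regular representation of $\R$. The horocycle flow has this property. So does an ergodic nilflow, on the orthogonal complement of its toral factor \cite{AGH}. It is natural to ask what happens after a smooth time-change.

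Smooth time-changes of horocycle flows are mixing, by Marcus \cite{Mar}. Their spectrum was shown to be absolutely continuous by Forni and Ulcigrai \cite{FU} and by Tiedra de Aldecoa \cite{Tie}; see Simonelli \cite{Sim} for other unipotent flows. Fayad, Forni and Kanigowski \cite{FFK} proved that it is countable Lebesgue, and did the same for a class of Kochergin flows. In all these cases short arcs are sheared along the flow at a rate faster than $t^{1/2}$.

For nilflows, Avila, Forni and Ulcigrai \cite{AFU} proved that non-trivial time-changes in a dense class are mixing in the Heisenberg case. Ravotti \cite{Rav} extended this to quasi-abelian filiform nilflows, and the four authors together to all nilflows \cite{AFRU}. Forni and Kanigowski \cite{FK} obtained rates of mixing in the Heisenberg case. It is conjectured in \cite{AFU} that the mixing time-changes have countable Lebesgue spectrum; see Question (e) in \S2.3 there. The difficulty, as explained in \cite{FK}, is that the shear is typically only of order $t^{1/2}$, which does not give square integrable correlations. We know of no published result on the spectral type of these mixing flows.

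Here we combine the two mechanisms of \cite{Rav}, decoupling and wrapping, to determine the spectrum. The results concern \emph{every} time-change satisfying an explicit cohomological condition, and no perturbation or randomization of the time-change is involved.

\subsection{Suspension flows over skew-translations}

Let $d\geq 2$ and write points of $\T^d$ as row vectors. We consider the maps
\begin{equation}\label{eq:T}
T\x=\x A+\mathbf b,
\end{equation}
where $\mathbf b=(b_1,\dots,b_d)\in\T^d$ and $A=(a_{i,j})$ is an upper triangular unipotent integer matrix with $a_{i,i+1}\neq0$ for all $i$. If $b_1$ is irrational, $T$ is uniquely ergodic \cite{Fur}. The projection $\pi_i$ onto the first $i$ coordinates defines a factor $T_i$ of $T$.

For a finite interval $I\subset\Z$ let $S_Ig=\sum_{k\in I}g\circ T^k$. Put $S_k=S_{[0,k)}$ for $k\geq0$ and $S_k=-S_{[k,0)}$ for $k<0$. A smooth function $\Psi>0$ defines the \emph{suspension flow} on $\{(\x,r):0\leq r<\Psi(\x)\}$ by
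\[
T^\Psi_t(\x,r)=(T^k\x,\ r+t-S_k\Psi(\x)),
\]
where $k$ is the integer for which the right-hand side lies in this space. Two roof functions are \emph{smoothly cohomologous} if their difference is a \emph{smooth coboundary} $u\circ T-u$, with $u$ smooth. They then define isomorphic flows.

The \emph{level} of $\Psi$ is the least $i\geq0$ such that $\Psi$ is smoothly cohomologous to a function of $x_1,\dots,x_i$. Levels $i\geq2$ can be read off from the Fourier coefficients, see Lemma \ref{le:cob}. For instance, $2+\cos 2\pi x_d$ has level $d$.

\begin{thm}\label{th:1}
Let $T$ be as in \eqref{eq:T}, with $b_1$ irrational, and let $\Psi>0$ be smooth.
\begin{itemize}
\item[(a)] If $\Psi$ has level at least $4$, or if $\Psi$ is real-analytic and has level $3$, then $\{T^\Psi_t\}$ has countable Lebesgue spectrum.
\item[(b)] Fix $A$, $b_2,\dots,b_d$ and $\Psi$. For almost every $b_1$, the same conclusion holds if $\Psi$ has level $3$, or if $\Psi$ is real-analytic and has level $2$. In particular, if $\Psi$ is real-analytic, then for almost every $b_1$ either $\Psi$ is smoothly cohomologous to a constant or $\{T^\Psi_t\}$ has countable Lebesgue spectrum.
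\end{itemize}
\end{thm}

The analytic statements apply to trigonometric polynomials, the roof functions of \cite{Rav}. A roof of level at most $1$ never gives Lebesgue spectrum, since the flow has a smooth suspension over a rotation as a factor, and this factor is not mixing \cite{Kat80}. We leave open the non-analytic roofs of level $2$ and the exceptional values of $b_1$ in (b). The exceptional null set may depend on $\Psi$.

\subsection{Time-changes of quasi-abelian filiform nilflows}

Let $F$ be the simply connected Lie group whose Lie algebra has a basis $\mathbf f_0,\dots,\mathbf f_d$ with non-zero brackets $[\mathbf f_0,\mathbf f_i]=\mathbf f_{i+1}$, $1\leq i<d$. For $d=2$ it is the Heisenberg group. Let $M$ be a compact quotient of $F$, with the basis adapted to the lattice as in \cite[\S6]{Rav}. Let $M_i$ be the maximal $i$-step quotient of $M$; thus $M_2$ is a Heisenberg nilmanifold.

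A vector $\mathbf w=\sum w_i\mathbf f_i$ generates a nilflow on $M$, which is uniquely ergodic when $w_0,w_1$ are rationally independent. For a smooth function $\tau>0$, the \emph{time-change} given by $\tau$ is the flow of the vector field $\mathbf w/\tau$. Two functions on $M$ are smoothly cohomologous if their difference is $\mathbf wu$ for a smooth $u$.

\begin{thm}\label{th:2}
Suppose that the nilflow is uniquely ergodic, and let $\tau>0$ be smooth.
\begin{itemize}
\item[(a)] The time-change has countable Lebesgue spectrum unless $\tau$ is smoothly cohomologous to a function on $M_3$. If $\tau$ is real-analytic, $M_3$ can be replaced by $M_2$.
\item[(b)] Fix $\tau$ and $w_0\neq0,w_2,\dots,w_d$. For almost every $w_1$, the time-change has countable Lebesgue spectrum unless $\tau$ is smoothly cohomologous to a function on $M_2$. If $\tau$ is real-analytic, it has countable Lebesgue spectrum unless $\tau$ is smoothly cohomologous to a constant.
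\end{itemize}
\end{thm}

\subsection{Outline of the paper}

Section \ref{s:2} deduces Theorem \ref{th:1} from three intermediate results. Spectral measures are given by oscillatory integrals with phase $S_k\Psi$. At each dyadic scale we discard the points where this phase is almost stationary for some $k$. Section \ref{s:3} shows that the spectrum is countable Lebesgue if the discarded sets are small enough. We therefore never need square integrable correlations.

To estimate these sets we use the observation of \cite{Rav} that segments in the $x_{d-1}$-direction wrap around the $x_d$-circles. Their shear along the flow is then, to leading order, the sum over time of the shear of the $x_d$-segments. At a stationary point it has a double zero as a function of time. In Section \ref{s:5}, an iterated Sard argument turns this into a zero of arbitrarily high order for a weighted Birkhoff sum of a high derivative of $\Psi$.

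Such zeros are excluded by an estimate on the level sets of Birkhoff sums, proved in Section \ref{s:4}. It is a multi-scale form of the decoupling argument of \cite{AFU} and \cite[\S5]{Rav}. The important point is that its exponent does not depend on which derivative of $\Psi$ is used. Section \ref{s:6} contains the proof of Theorem \ref{th:2}.

\section{Proof of Theorem \ref{th:1}}\label{s:2}

\subsection{Notation and coboundaries}

Let $e(t)=\exp(2\pi\mathrm it)$ and $e_\bl(\x)=e(\bl\cdot\x)$. We write $\|g\|_W$ for the sum of the moduli of the Fourier coefficients of $g$, and $[g]$ for its average in $x_d$. Let $\mathscr Q$ be the space of smooth real functions with $[g]=0$, and let $\Psi^\perp=\Psi-[\Psi]$. Implicit constants may depend on $T$ and on the functions involved, but never on the scales.

Since $a_{i,i+1}\neq0$, there are vectors $\bv_0=\mathbf e_d$ and $\bv_r\in\operatorname{span}(\mathbf e_{d-r},\dots,\mathbf e_d)$, $1\leq r<d$, with $\bv_r\log A=r\bv_{r-1}$. If $V_r$ is the derivative along $\bv_r$, then
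\begin{equation}\label{eq:wrap}
\bv_rA^k=\sum_{s=0}^r\binom rsk^s\bv_{r-s},\qquad
V_r(g\circ T^k)=\sum_{s=0}^r\binom rsk^s(V_{r-s}g)\circ T^k.
\end{equation}
The function $e_\bl\circ T^k$ is a unimodular multiple of a character $e_{\bl(k)}$, where $\bl(k)\cdot\bv=\bl\cdot\bv A^k$. In particular $\bl(k)\cdot\bv_1=l_dk+\bl\cdot\bv_1$, so the $\bl(k)$ are distinct if $l_d\neq0$. Hence
\begin{equation}\label{eq:L2}
\Big\|\sum_kc_k\,g\circ T^k\Big\|_2\leq\|g\|_W\Big(\sum_k|c_k|^2\Big)^{1/2}\qquad(g\in\mathscr Q).
\end{equation}

Every $g\in\mathscr Q$ can be written as $\sum_\bl\sum_kc_{\bl,k}\,e_\bl\circ T^k$, where $\bl$ runs over representatives of the orbits $\{\bl(k)\}$. The next lemma is a variant of \cite[Theorem 11.25]{Kat03} and \cite[\S3]{Rav}.

\begin{lemma}\label{le:cob}
For $g\in\mathscr Q$ we have $\Var(g):=\lim_n n^{-1}\|S_ng\|_2^2=\sum_\bl|\sum_kc_{\bl,k}|^2$. This variance vanishes if and only if $g$ is a smooth coboundary.
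\end{lemma}

\begin{proof}
Distinct orbits are orthogonal, and an orbit contributes $\sum_{k,k'}c_{\bl,k}\overline{c_{\bl,k'}}(1-|k-k'|/n)_+$. The formula follows by dominated convergence. Coboundaries clearly have zero variance.

Conversely, if $\Var(g)=0$, set $u_{\bl,k}=\sum_{h>k}c_{\bl,h}=-\sum_{h\leq k}c_{\bl,h}$. Then $u=\sum u_{\bl,k}\,e_\bl\circ T^k$ formally solves $u\circ T-u=g$. The $(d-1)$-th entry of $\bl(h)$ is affine in $h$ with non-zero integer slope. So on one of the two ranges of summation we have $|h-k|\leq|\bl(h)|$, and hence $|\bl(k)|\leq C|\bl(h)|^{d+1}$. The coefficients of $u$ therefore decay rapidly.
\end{proof}

\subsection{Stationary points}

Let $R=2^j$. For $q,m\geq0$ and $0\leq k\leq8R$, define
\[
\Phi_{q,m}(\x,k)=\frac1{\sqrt R}\sum_{0\leq h<k}\Big(\frac{h-k}R\Big)^m(V_0^q\Psi)(T^h\x).
\]
Let $D^k_r$ be the derivative along $R^{-r}\bv_rA^{-k}$. By \eqref{eq:wrap}, $D_r^k(g\circ T^h)$ equals $((h-k)/R)^r(V_0g)\circ T^h+O(1/R)$. The same applies to repeated derivatives, so
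\begin{equation}\label{eq:der}
D^k_{r_1}\cdots D^k_{r_n}\Phi_{q,m}(\cdot,k)=\Phi_{q+n,\,m+r_1+\dots+r_n}(\cdot,k)+O(R^{-1/2})
\end{equation}
uniformly on $\T^d$. Note that $\Phi_{0,0}(\cdot,k)=R^{-1/2}S_k\Psi$.

\begin{defin}
Let $B_j$ be the set of $\x$ such that, for some $k\in(R,4R)$,
\[
\max_{m\leq1}|\Phi_{1,m}(\x,k)|\leq R^{-1/10}\qquad\text{or}\qquad\max_{m\leq2}|\Phi_{2,m}(\x,k)|\geq R^{1/10}.
\]
\end{defin}

The following two propositions are proved in Section \ref{s:3}. The second is the spectral counterpart of \cite[Proposition 2.1]{Rav}.

\begin{prop}\label{pr:crit}
Let $b_1$ be irrational and $\Psi>0$ smooth. If $\sum_j\Leb(B_j)^{1/2}<\infty$, then $\{T^\Psi_t\}$ has countable Lebesgue spectrum.
\end{prop}

\begin{prop}\label{pr:lift}
Let $b_1$ be irrational and let $\psi>0$ be a smooth function on $\T^i$, with $i<d$. If the suspension flow over $T_i$ with roof $\psi$ has countable Lebesgue spectrum, then so does $\{T_t^{\psi\circ\pi_i}\}$.
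\end{prop}

Our main estimate is proved in Sections \ref{s:4} and \ref{s:5}. Its second part will let us treat the rotation number as an additional coordinate.

\begin{thm}\label{th:main}
Let $d\geq3$ and let $\Psi$ be a smooth real function.
\begin{itemize}
\item[(i)] Suppose that $b_1$ is irrational and $\Var(\Psi^\perp)>0$. If $d=3$, suppose also that $\Psi$ is real-analytic. Then $\Leb(B_j)=O(j^{-4})$.
\item[(ii)] Suppose that $b_1=0$, so that $T$ induces a skew-translation on each torus $\{x_1=t\}$. Suppose that the restriction of $\Psi^\perp$ to $\{x_1=t_0\}$ has positive variance. If $d=3$, suppose also that $\Psi$ is real-analytic on this torus. Then $t_0$ has a neighbourhood $\mathcal I$ such that $\Leb(B_j\cap\{x_1\in\mathcal I\})=O(j^{-4})$.
\end{itemize}
\end{thm}

\subsection{Conclusion of the proof of Theorem \ref{th:1}}

Let $\Psi$ have level $i\geq2$, and let $\psi_i$ be its average over the last $d-i$ coordinates. This averaging commutes with $T$, so $\Psi$ is smoothly cohomologous to $\psi_i\circ\pi_i$. Since $i$ is minimal, Lemma \ref{le:cob} for $T_i$ gives $\Var(\psi_i^\perp)>0$. By Proposition \ref{pr:lift}, it is enough to treat the roof $\psi_i$ over $T_i$. Part (a) then follows from Theorem \ref{th:main}(i) and Proposition \ref{pr:crit}.

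For part (b), note that $\psi_i$ does not depend on $b_1$. Consider the map
\[
(t,\x)\mapsto(t,\ \x A_i+(t,b_2,\dots,b_i))
\]
of $\T^{i+1}$, where $A_i$ is the linear part of $T_i$. It has the form \eqref{eq:T}, with translation zero in the first coordinate. The slice at height $t$ of its set $B_j$ is the set $B_j^t$ associated with $T_i$ when $b_1=t$.

By Theorem \ref{th:main}(ii), every $t_0$ for which $\Var(\psi_i^\perp)>0$ has a neighbourhood $\mathcal I$ with $\int_{\mathcal I}\Leb(B^t_j)^{1/2}dt=O(j^{-2})$. Countably many such neighbourhoods cover all these $t_0$. Hence Proposition \ref{pr:crit} applies for almost all of them.

Finally, for Diophantine $b_1$ every smooth function of $x_1$ is smoothly cohomologous to a constant, so level $1$ does not occur. \qed

\begin{remark}\label{rk:par}
The proof of (b) is local in $t=b_1$. It applies without change when the roof depends smoothly on $t$, provided that in the analytic case each roof is analytic.
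\end{remark}

\section{Proof of Propositions \ref{pr:crit} and \ref{pr:lift}}\label{s:3}

\subsection{Spectral measures}

Fix $0<c\leq\min\Psi$. For $g\in L^2(\T^d)$ put $g^c(\x,r)=g(\x)\one_{[0,c]}(r)$. As $c$ varies and $g$ runs over the characters, these functions and their images under the flow span a dense subspace of $L^2$.

Let $\phi(t)=(c-|t|)_+$. Its Fourier transform $\widehat\phi$ is integrable and positive almost everywhere; put $d\nu=\widehat\phi(\lambda)d\lambda$. Consider the unitary operators $U_\lambda g=e(-\lambda\Psi)\,g\circ T$. Then
\begin{equation}\label{eq:corr}
\langle g^c\circ T^\Psi_t,h^c\rangle=\sum_k\int\phi(t-S_k\Psi)\,(g\circ T^k)\,\overline h\,d\x=\sum_k\int e(\lambda t)\langle U^k_\lambda g,h\rangle\,d\nu(\lambda),
\end{equation}
and the $k$-th term vanishes when $|k|\geq1+|t|/c$. Define
\[
Q_R=\sum_k\Big(1-\frac{|k|}R\Big)_+U^k_\lambda,\qquad W_R=2Q_{2R}-Q_R,\qquad\Delta_R=W_{2R}-W_R.
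\]
The operator $Q_R$ is positive semidefinite. The coefficient of $U_\lambda^k$ in $W_R$ is $1$ for $|k|\leq R$, and $\Delta_R$ involves only $R<|k|<4R$.

For a family $\bg=(g_1,\dots,g_n)$ put $\|\bg\|^2=\sum\|g_a\|_2^2$. For an operator $X$, let $X(\bg,\bh)$ be the matrix with entries $\langle Xg_a,h_{a'}\rangle$. We denote the trace norm by $\|\cdot\|_{\tr}$.

\begin{lemma}\label{le:tv}
We have $\int\|Q_R(\bg,\bh)\|_{\tr}\,d\nu\leq c\,\|\bg\|\,\|\bh\|$.
\end{lemma}

\begin{proof}
By positivity, $\|Q_R(\bg,\bh)\|_{\tr}^2\leq\tr Q_R(\bg,\bg)\,\tr Q_R(\bh,\bh)$. At $t=0$ only the term $k=0$ of \eqref{eq:corr} is non-zero, so $\int\tr Q_R(\bg,\bg)\,d\nu=c\|\bg\|^2$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

Thus the measures $\langle W_Rg,h\rangle\,d\nu$ have bounded total variation. By \eqref{eq:corr}, their Fourier transforms converge pointwise to the correlation function. So they converge, as distributions, to the spectral measure of the pair $g^c,h^c$.

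\subsection{Shearing}

Fix a compact set $\Lambda\subset\R\setminus\{0\}$ and a constant $C_0$.

\begin{lemma}\label{le:shear}
Let $R=2^j$. Let $\bg$ be a family of $n\leq R^{5/4}$ characters $e_\bl$, with $|l_1|\leq R^{5/4}$ and $|l_2|,\dots,|l_d|\leq C_0$. Then
\[
\int_\Lambda\|\Delta_R(\bg,\bg)\|_{\tr}\,d\nu=O\big(n(\Leb(B_j)^{1/2}+R^{-1})\big).
\]
\end{lemma}

\begin{proof}
Fix a smooth compactly supported probability density $\omega$ on $\R^2$, and set
\[
\mathbf y(u)=R^{-1/3}(u_0\bv_0+u_1\bv_1/R),\qquad\chi(\x)=\int(1-\one_{B_j})(\x-\mathbf y(u))\,\omega(u)\,du.
\]
Then $0\leq\chi\leq1$ and $\|1-\chi\|_2\leq\Leb(B_j)^{1/2}$. By Lemma \ref{le:tv}, replacing $\bg$ by $\chi\bg$ changes the integral by at most $12cn\Leb(B_j)^{1/2}$.

It now suffices to show that $\langle U^k_\lambda(\chi g),\chi h\rangle=O(R^{-4})$ for $g,h\in\bg$, $\lambda\in\Lambda$ and $R<|k|<4R$. Taking adjoints, we may assume $k>0$. The inner product equals
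\[
\int_{\T^d\setminus B_j}\int e(-\lambda f(u))\,a(u)\,\omega(u)\,du\,d\x,
\]
where $f$ and $a$ are the values at $\x+\mathbf y(u)$ of $S_k\Psi$ and of $((\chi g)\circ T^k)\,\overline h$ respectively.

We have $\mathbf y(u)A^k=\mathbf y(u_0+ku_1/R,u_1)$. It follows that all derivatives of $a$ are bounded, and that the derivatives of $f$ of order $s\geq3$ are $O(R^{1-s/3})=O(1)$. Since $\x\notin B_j$, formula \eqref{eq:der} shows that $|\nabla f(0)|$ is at least a constant times $R^{1/15}$, and that the second derivatives of $f$ at $0$ are $O(R^{-1/15})$.

So, on the support of $\omega$, the function $f$ is the sum of an affine function with large gradient and a function with bounded derivatives. Integration by parts shows that the inner integral decays faster than every power of $R$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:crit}}

For a fixed family $\bg$ of characters, Lemma \ref{le:shear} shows that $W_{2^j}(\bg,\bg)$ converges in $L^1(\Lambda,\nu)$, for every $\Lambda$. Call the limit $\rho(\lambda)$. On $\R\setminus\{0\}$, the matrix of spectral measures of the $g_a^c$ is then $\rho\,d\nu$. The flow is ergodic, so the atom at $0$ comes only from the constants. Hence the spectrum is absolutely continuous.

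As in \cite{FFK}, we use the fact that the spectral multiplicity at almost every $\lambda$ is at least the rank of $\rho(\lambda)$. Suppose that the multiplicity is at most $m<\infty$ on a compact set $\Lambda\subset\R\setminus\{0\}$ of positive Lebesgue measure. The value $m=0$ is allowed.

Let $n\to\infty$ along the denominators of the convergents of $b_1$. Take $g_a=e(ax_1)$ for $1\leq a\leq n$, and let $R$ be the power of $2$ in $[n^{4/5},2n^{4/5})$. Put $\rho_0=W_R(\bg,\bg)$. By Lemma \ref{le:shear},
\begin{equation}\label{eq:tail}
\int_\Lambda\|\rho-\rho_0\|_{\tr}\,d\nu=o(n).
\end{equation}

Write $\|t\|$ for the distance from $t$ to $\Z$. We have $\|nb_1\|\leq1/n$, and the points $kb_1$, $0\leq k<n$, are $1/(2n)$-separated. Since $\langle U^k_\lambda g_a,g_a\rangle=e(akb_1)\langle U^k_\lambda1,1\rangle$, we get
\[
|\tr\rho_0-n|\leq\sum_{0<|k|<2R}\Big|\sum_{a=1}^ne(akb_1)\Big|\leq\sum_{0<|k|<2R}\frac{2|k|}{n\|kb_1\|}=O(R\log n)=o(n).
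\]
On the other hand, $\rho_0$ has operator norm at most $3R$. Let $P$ be the orthogonal projection onto the range of $\rho(\lambda)$. For almost every $\lambda\in\Lambda$,
\[
\tr\rho_0=\tr(P\rho_0)+\tr\big((1-P)(\rho_0-\rho)\big)\leq3mR+\|\rho-\rho_0\|_{\tr}.
\]
Integrating over $\Lambda$, we contradict \eqref{eq:tail}. So the multiplicity is infinite Lebesgue almost everywhere. \qed

\subsection{Proof of Proposition \ref{pr:lift}}

Let $\Psi=\psi\circ\pi_i$. The factor already has infinite multiplicity almost everywhere. We only need to show that $e_\bl^c$ has absolutely continuous spectral measure when the last non-zero entry $l_s$ of $\bl$ has index $s>i$.

The integral $\langle U^k_\lambda e_\bl,e_\bl\rangle$ has phase $\bl\cdot(T^k\x-\x)-\lambda S_k\Psi(\x)$. Its derivative in $x_{s-1}$ is
\[
k\,l_s\,a_{s-1,s}-\lambda S_k(\partial_{s-1}\Psi).
\]
By unique ergodicity the second term is $o(k)$, uniformly for bounded $\lambda$. The higher derivatives in $x_{s-1}$ are $O(k)$. Two integrations by parts give $\langle U^k_\lambda e_\bl,e_\bl\rangle=O(k^{-2})$. Hence $\langle W_Re_\bl,e_\bl\rangle$ converges locally uniformly in $\lambda$, and the spectral measure has a density. \qed

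\section{Level sets of Birkhoff sums}\label{s:4}

In this section $d\geq3$, and $b_1$ is irrational or zero. In the first case let $\cO=\T^d$. In the second let $\cO=\{x_1\in\mathcal I\}$, where $\mathcal I$ is a compact interval. In both cases $\cO$ is $T$-invariant. Let $\E$ be the conditional expectation with respect to $x_1$.

\subsection{Moments}

\begin{lemma}\label{le:two}
Let $l_d\neq0$ and $l'_d\neq0$. Every $\xi\notin\Z\mathbf e_1$ has at most two representations $\xi=\bl(k)+\bl'(k')$. The pairs $(k,k')$ with $\bl(k)+\bl'(k')\in\Z\mathbf e_1$ form a single diagonal $\{k'-k=\mathrm{const}\}$, or the empty set.
\end{lemma}

\begin{proof}
Put $X=\bl(k)\cdot\bv_1$ and $X'=\bl'(k')\cdot\bv_1$; these determine $k$ and $k'$. By \eqref{eq:wrap},
\[
\xi\cdot\bv_1=X+X',\qquad\xi\cdot\bv_2=X^2/l_d+X'^2/l'_d+\mathrm{const}.
\]
This system has at most two solutions, unless $l_d+l_d'=0$ and $\xi\cdot\bv_1=0$. The latter case includes all $\xi\in\Z\mathbf e_1$, because $d\geq3$. In that case $k'-k$ is determined, and along this diagonal $\xi$ runs through an orbit of a unipotent matrix. Such an orbit is either injective or a fixed point, and the fixed points are exactly the multiples of $\mathbf e_1$.
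\end{proof}

Let $g,g'\in\mathscr Q$. Expanding in Fourier series, we get for every finite $\mathcal P\subset\Z^2$
\begin{equation}\label{eq:pairs}
\Big\|(1-\E)\sum_{(k,k')\in\mathcal P}(g\circ T^k)(g'\circ T^{k'})\Big\|_2\leq(2\#\mathcal P)^{1/2}\|g\|_W\|g'\|_W.
\end{equation}
Taking $\bl=\bl'$ in the lemma gives $\|S_Ie_\bl\|_4^4\leq2|I|^2$, so
\begin{equation}\label{eq:L4}
\|S_Ig\|_4\leq2\|g\|_W|I|^{1/2}.
\end{equation}
Moreover, $\E(S_Ie_\bl\,S_Ie_{\bl'})$ is either zero or a Birkhoff sum of a character of $x_1$, of length $|I|-O(1)$. By dominated convergence, the limit
\begin{equation}\label{eq:sigma}
\sigma(g,g')=\lim_{|I|\to\infty}|I|^{-1}\E(S_Ig\,S_Ig')
\end{equation}
exists uniformly, and $|\sigma(g,g')|\leq\|g\|_W\|g'\|_W$. If $b_1$ is irrational, $\sigma(g,g')$ is constant and $\sigma(g,g)=\Var(g)$. If $b_1=0$, it is a continuous function of $x_1$, and $\sigma(g,g)(t)$ is the variance on $\{x_1=t\}$.

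\begin{defin}
Let $0<\kappa<1$. A function $g\in\mathscr Q$ is \emph{$\kappa$-regular} on $\cO$ if there is a trigonometric polynomial $g'\in\mathscr Q$ such that
\[
\sigma(g,g)<1,\qquad\sigma(g',g')<1,\qquad\sigma(g,g')>\kappa\qquad\text{on }\cO.
\]
If $d=3$, we also require that $|l_d|$ is the same for all frequencies $\bl$ of $g'$.
\end{defin}

\begin{thm}\label{th:level}
For every $\kappa$ there is $\beta>0$, depending only on $\kappa$, with the following property. Let $g$ be $\kappa$-regular on $\cO$, let $0<\gamma<1$, and let $L=2^N$ be large enough. Then there are sets $\mathcal G_s\subset\cO$, $0\leq s<L$, with $\Leb(\cO\setminus\mathcal G_s)\leq N^{-4}$, such that for all $\x\in\cO$ and $t\in\R$
\[
\#\big\{0\leq s<L:\ \x\in\mathcal G_s,\ |S_sg(\x)-t|\leq L^{(1-\gamma)/2}\big\}\leq L^{1-\beta\gamma}.
\]
\end{thm}

We fix constants depending only on $\kappa$. Let $\eta=\kappa/40$ and $8\theta=(\kappa/8)^4/27$, and let $\Gamma$ be a power of $2$ with $8/(\Gamma\eta^2)\leq\theta$.

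\subsection{One scale}

Fix a smooth non-decreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\ell$ be a power of $2$. Given intervals $I,I'\subset[-\ell,\ell]$ with $|I|=\ell/2$ and $|I'|\leq\ell/\Gamma$, we call
\begin{equation}\label{eq:F}
F=\frac12\,\zeta\Big(\frac{|S_Ig|}{\eta\sqrt\ell}-4\Big)-\zeta\Big(\frac{2|S_{I'}g|}{\eta\sqrt\ell}-1\Big)
\end{equation}
a \emph{test function of scale $\ell$}. It is positive when the sum over $I$ is large and the sum over $I'$ is small.

For $I=[k,k')$ and $h\geq0$ we have the decoupling identity $S_Ig\circ T^h-S_Ig=S_hg\circ T^{k'}-S_hg\circ T^k$. Together with \eqref{eq:wrap} and \eqref{eq:L2}, it gives
\begin{equation}\label{eq:slow}
\|F\circ T^h-F\|_1=O(\sqrt{h/\ell}),\qquad\|V_rF\|_1=O(\ell^r).
\end{equation}
The same bounds hold for $[F]$.

Fix an even Schwartz probability density $w$ on $\R$ whose Fourier transform is supported in $[-1,1]$. Let $r_0=\min(3,d-1)$. For $K$ a power of $16$ with $K^2\leq\ell$, define
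\[
\cA f(\x)=\int[f]\Big(\x+\sum_{r=1}^{r_0}u_rK\ell^{-r}\bv_r\Big)\prod_{r=1}^{r_0}w(u_r)\,du.
\]
This is a self-adjoint averaging operator. It annihilates $e_\xi$ unless
\begin{equation}\label{eq:supp}
|\xi\cdot\bv_r|\leq\ell^r/K\qquad\text{for }0\leq r\leq r_0.
\end{equation}

\begin{lemma}\label{le:one}
If $K$ is large enough, every test function of scale $\ell$ satisfies $\cA F\geq3\theta$ on $\cO$, outside a set of measure $O(K^{-1/4})$.
\end{lemma}

\begin{proof}
Below, $o(\ell)$ denotes terms which are uniformly small compared with $\ell$ as $K\to\infty$.

\emph{Second moments.} For fixed $\bl,\bl'$, only $O(\ell^2/K)$ pairs $k,k'\in[-\ell,\ell]$ give a frequency $\bl(k)+\bl'(k')$ satisfying \eqref{eq:supp}, with an absolute implied constant. By Lemma \ref{le:two} and \eqref{eq:sigma}, for $f,f'\in\mathscr Q$ and every interval $J\subset[-\ell,\ell]$, the function $\cA(S_Jf\,S_Jf')$ equals $\sigma(f,f')|J|+o(\ell)$, up to an error of $L^2$ norm $O(\ell K^{-1/2})$.

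Put $S=S_Ig$ and $S'=S_Ig'$. By Chebyshev's inequality, on $\cO$ and outside a set of measure $O(1/K)$,
\begin{equation}\label{eq:second}
\cA(S^2)\leq\ell,\quad\cA(S'^2)\leq\ell,\quad\cA(SS')\geq\kappa\ell/4,\quad\cA((S_{I'}g)^2)\leq2\ell/\Gamma.
\end{equation}

\emph{Fourth moment.} We use the biorthogonality argument of Fefferman and C\'ordoba \cite{Fef,Cor}. Cut $I$ into consecutive blocks $J$ of length $\ell K^{-1/4}$, and put $Q=\sum_J(S_Jg')^2$.

Suppose that $\cA(S_{J_1}g'\cdots S_{J_4}g')$ is not identically zero. We have $\bl(k)\cdot\bv_r=l_dk^r+O(\ell^{r-1})$ for $r\geq 1$. So, by \eqref{eq:supp}, there are points $t_a\in J_a/\ell$ and last entries $n_a$ of frequencies of $g'$ such that
\[
\sum_{a=1}^4n_at_a^r=O(1/K)\qquad(0\leq r\leq r_0).
\]
If $r_0=3$, we test these relations against the cubic polynomial vanishing at three of the points. This gives $\prod_{a'\neq a}|t_a-t_{a'}|=O(1/K)$ for each $a$. Hence the two smallest points are within $O(K^{-1/3})$ of each other, and so are the two largest.

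If $r_0=2$, then $d=3$, and after relabelling $n_1=n_2=-n_3=-n_4$. Eliminating $t_2$, we get $(t_1-t_3)(t_1-t_4)=O(1/K)$. Since $t_1+t_2=t_3+t_4+O(1/K)$, the points again form two pairs, each of diameter $O(K^{-1/2})$.

In both cases the four blocks form two pairs of equal or adjacent blocks. There are three ways to pair four indices, so $\cA(S'^4)\leq3\,\cA((3Q)^2)=27\,\cA(Q^2)$.

By \eqref{eq:pairs} and \eqref{eq:sigma}, $\|Q-\E Q\|_2=O(\ell K^{-1/8})$ and $\E Q=\sigma(g',g')\ell/2+o(\ell)$. Now use $Q^2\leq2(\E Q)^2+2(Q-\E Q)^2$ and Markov's inequality. On $\cO$, outside a set of measure $O(K^{-1/4})$, we obtain $\cA(Q^2)\leq\ell^2$, and so $\cA(S'^4)\leq27\ell^2$.

\emph{Conclusion.} Let $P=\cA\one_{\{|S|\geq5\eta\sqrt\ell\}}$. At a point where all these bounds hold, H\"older's inequality gives
\[
\kappa\ell/4\leq\cA(SS')\leq5\eta\ell+(27P)^{1/4}\ell.
\]
Hence $P\geq8\theta$. The last term of \eqref{eq:F} is at most $4(S_{I'}g)^2/(\eta^2\ell)$. By \eqref{eq:second}, we conclude that $\cA F\geq4\theta-8/(\Gamma\eta^2)\geq3\theta$.
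\end{proof}

\subsection{Decoupling}

We need a form of Azuma's inequality \cite{Azu} that allows small errors.

\begin{lemma}\label{le:az}
Let $f_1,\dots,f_n$ be real functions bounded by $2$ on a space of measure at most $1$. Put $G_\nu=\exp(-\frac\theta8\sum_{\mu<\nu}f_\mu)$. If $\int f_\nu G_\nu\geq-1/n$ for all $\nu$, then the set $\{\sum f_\nu\leq-\theta n\}$ has measure at most $2e^{-\theta^2n/16}$.
\end{lemma}

\begin{proof}
From $e^{-y}\leq1-y+y^2$, valid for $|y|\leq1$, we get $\int G_{\nu+1}\leq(1+\theta^2/16)\int G_\nu+\theta/(8n)$. Hence $\int G_{n+1}\leq2e^{\theta^2n/16}$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{le:dec}
Let $F_1,\dots,F_n$ be test functions of scales $K^2\leq\ell_1<\dots<\ell_n$, with $\ell_{\nu+1}\geq K^2\ell_\nu$. Suppose that $K\geq2^{10n}$ and that $K$ is large enough. Then $\sum F_\nu\geq\theta n$ on $\cO$, outside a set of measure $4e^{-\theta^2n/16}$.
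\end{lemma}

\begin{proof}
We apply Lemma \ref{le:az} twice on $\cO$. Each $G_\nu$ is at most $2^n$, and is $2^n$-Lipschitz in each $f_\mu$. We extend $G_\nu$ by zero outside $\cO$. The errors below are all $O(n2^nK^{-1/4})$, which is less than $1/n$.

First take $f_\nu=[F_\nu]-3\theta$, and let $\cA$ be the operator of scale $\ell_\nu$. The function $G_\nu$ does not depend on $x_d$, and involves only scales at most $\ell_\nu/K^2$. By the second bound in \eqref{eq:slow}, $\|\cA G_\nu-G_\nu\|_1=O(n2^n/K)$. The boundary of $\cO$ contributes $O(2^nK/\ell_\nu)$, which is included in this bound. Since $\cA$ is self-adjoint,
\[
\int f_\nu G_\nu=\int(\cA F_\nu-3\theta)\,G_\nu+O(n2^n/K).
\]
By Lemma \ref{le:one}, this is at least $-1/n$. Hence $\sum[F_\nu]\geq2\theta n$ outside a set of measure $2e^{-\theta^2n/16}$.

Next take the functions $F_\nu-[F_\nu]$, now in \emph{decreasing} order of scale. Let $f$ be one of them, of scale $\ell$, and let $G$ be the corresponding weight. Write $f=V_0\tilde f$ with $[\tilde f]=0$. Then $\tilde f$ is bounded and $\|V_1\tilde f\|_1=O(\ell)$. The wrapping formula \eqref{eq:wrap} gives
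\[
h\,f\circ T^h=V_1(\tilde f\circ T^h)-(V_1\tilde f)\circ T^h.
\]
Integrating by parts, we get $\int(f\circ T^h)f=O(\min(1,\ell/|h|))$. So the average of $f\circ T^h$ over $0\leq h<K\ell$ has $L^2$ norm $O((\log K/K)^{1/2})$.

The weight $G$ involves only scales at least $K^2\ell$. By the first bound in \eqref{eq:slow}, $\|G\circ T^h-G\|_1=O(n2^nK^{-1/2})$ for these $h$. Averaging the identity $\int fG=\int(f\circ T^h)(G\circ T^h)$ over $h$, we obtain $|\int fG|\leq1/n$. Hence $\sum(F_\nu-[F_\nu])\geq-\theta n$ outside a set of measure $2e^{-\theta^2n/16}$. Adding the two estimates proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th:level}}

Let $N'=\lfloor\gamma N/(2\log_2\Gamma)\rfloor$, and let $\ell_\nu=L\Gamma^{-\nu}$ for $0\leq\nu\leq N'$. All these scales are at least $L^{1-\gamma/2}$.

For $0\leq s<L$ and $0\leq\nu<N'$, let $s_\nu$ be $s$ rounded down to a multiple of $\ell_{\nu+1}$. Let $s_\nu^*$ be obtained from $s_\nu$ by changing the binary digit of value $\ell_\nu/2$. Define $F_{\nu,s}$ by \eqref{eq:F}, with $\ell=\ell_\nu$, with $I$ the half-open interval between $s_\nu$ and $s^*_\nu$, and with $I'=[s_\nu,s)$. Then $F_{\nu,s}\circ T^{-s}$ is a test function of scale $\ell_\nu$. Set
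\[
\mathcal G_s=\Big\{\x\in\cO:\ \sum_{\nu<N'}F_{\nu,s}(\x)\geq\theta N'\Big\}.
\]
Let $K=16^{\lceil N^{3/4}\rceil}$, and split the indices $\nu$ into residue classes modulo $8\lceil N^{3/4}\rceil$. The size of each class is comparable to $N^{1/4}$, and Lemma \ref{le:dec} applies to each class. Summing over the classes, we get $\Leb(\cO\setminus\mathcal G_s)\leq N^{-4}$ for large $N$.

Now fix $\x$ and $t$. Consider the following functions of $s$:
\[
X_\nu=\one\{|S_{s_\nu}g(\x)-t|>2\eta\sqrt{\ell_\nu}\},\qquad Y_\nu=\one\{|S_{s_\nu}g(\x)-S_{s^*_\nu}g(\x)|>4\eta\sqrt{\ell_\nu}\}.
\]
If $Y_\nu=1$, then $X_\nu=1$ at $s_\nu$ or at $s^*_\nu$. So $f_\nu=X_\nu-Y_\nu/2$ has non-negative mean on every dyadic interval of length $\ell_\nu$. The functions $f_\mu$ with $\mu<\nu$ are constant on these intervals. By Lemma \ref{le:az} for the uniform measure on $[0,L)$,
\[
\#\Big\{s:\ \sum f_\nu(s)\leq-\theta N'\Big\}\leq2Le^{-\theta^2N'/16}.
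\]
For large $N$ this is at most $L^{1-\beta\gamma}$, where $\beta=\theta^2/(64\log_2\Gamma)$.

Finally, suppose that $|S_sg(\x)-t|\leq L^{(1-\gamma)/2}$. For large $L$ this is at most $\eta\sqrt{\ell_\nu}$ for every $\nu$. So $X_\nu(s)=1$ forces $|S_{[s_\nu,s)}g(\x)|>\eta\sqrt{\ell_\nu}$. Comparing with \eqref{eq:F}, we see that $f_\nu(s)\leq-F_{\nu,s}(\x)$. If also $\x\in\mathcal G_s$, then $\sum f_\nu(s)\leq-\theta N'$, so $s$ belongs to the set we have just counted. \qed

\section{Proof of Theorem \ref{th:main}}\label{s:5}

\subsection{Regular derivatives}

\begin{lemma}\label{le:reg}
Under the assumptions of Theorem \ref{th:main}, there is $\kappa>0$ such that the following holds for arbitrarily large $p$. Some real linear combination $g$ of the functions $V_0^q\Psi$, $2p\leq q\leq3p$, is $\kappa$-regular on $\cO$. In case (ii), $\cO=\{x_1\in\mathcal I\}$ for a neighbourhood $\mathcal I$ of $t_0$ which may depend on $p$.
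\end{lemma}

\begin{proof}
In case (ii) we compute all variances on $\{x_1=t_0\}$. By continuity of $\sigma$, strict inequalities persist on a neighbourhood.

For $n\geq1$, let $\sigma_n^2$ be the variance of the part of $\Psi$ with $l_d=\pm n$. These numbers are not all zero, and the different parts are orthogonal for $\sigma$. If $\Pi$ is a real even polynomial, then multiplication of the Fourier coefficients by $l_d^{2p}\Pi(l_d)$ is a real polynomial in $V_0$. It sends $\Psi$ to a function $g\in\mathscr Q$ with
\[
\Var(g)=\sum_n(n^{2p}\Pi(n)\sigma_n)^2.
\]

If $d\geq4$, take for $\Pi$ the constant for which $\Var(g)=3/4$. Let $g'$ be a partial Fourier sum of $g$ which is close to $g$ in the norm $\|\cdot\|_W$. This gives $\kappa=1/2$.

Let $d=3$. It suffices to find $\Pi$ of degree at most $p$ such that a single term $n=n_*$ carries a fixed proportion of $\Var(g)$. Indeed, we then normalize $g$, and take for $g'$ a normalized partial Fourier sum of its part with $l_d=\pm n_*$.

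By analyticity, $\sigma_n$ decays exponentially. Hence $M(q)=\max_nn^q\sigma_n$ is at most $(Cq)^q$. Define $Y(q)$ by $M(2q)=Y(q)^qM(q)$. The function $\mu(q)=q^{-1}\log M(q)-\log q$ is bounded above, and satisfies
\[
\mu(2q)=\tfrac12\mu(q)+\tfrac12\log(Y(q)/q)-\log2.
\]
So $Y(q)/q$ does not tend to infinity along the powers of $2$. Choose a large power $p$ of $2$ such that $Y=Y(2p)\leq C'p$, with $C'$ independent of $p$. Let $n_*$ attain the maximum $M(2p)$. Then $n_*\leq Y$, and for all $n$
\[
n^{2p}\sigma_n\leq M(2p)\min\{1,(Y/n)^{2p}\}.
\]
Write $n_*=2Y\cos\vartheta_*$ with $0<\vartheta_*<\pi/2$. Let $\Pi$ be the even polynomial of degree less than $p$ defined by
\[
\Pi(2Y\cos\vartheta)=\frac2p\sum_{0\leq k<p/2}\cos(2k\vartheta_*)\cos(2k\vartheta).
\]
The standard bounds for the Dirichlet kernel give $\Pi(n_*)\geq1/4$, and
\[
|\Pi(n)|\leq\min\Big\{1,\frac{CY}{p\,|n-n_*|}\Big\}\qquad\text{for }1\leq n\leq2Y.
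\]
For $n>2Y$, the growth bound for Chebyshev polynomials gives $|\Pi(n)|\leq(n/Y)^p$. Since $Y\leq C'p$, we conclude that $\Var(g)\leq C''M(2p)^2$, with $C''$ independent of $p$. The term $n=n_*$ is at least $M(2p)^2/16$.
\end{proof}

Let $\beta=\beta(\kappa)$ be given by Theorem \ref{th:level}. From now on we fix $p>8/\beta$, together with $g$ and $\cO$ as in Lemma \ref{le:reg}. We write $X\lessapprox Y$ for $X=O(j^2Y)$, and we assume that $j$ is large.

\subsection{Dependence on time}

By \eqref{eq:L4}, for a fixed $q\geq 1$ and an interval $I$, the set where $|S_IV_0^q\Psi|>j^2\sqrt R\,(|I|/R)^{1/8}$ has measure $O(j^{-8}(|I|/R)^{3/2})$. We sum this over all dyadic intervals in $[0,8R)$. Every interval is a union of dyadic ones, with at most two of each length. We obtain a set $\Omega$, whose complement has measure $O(j^{-8})$, on which
\begin{equation}\label{eq:holder}
|S_IV_0^q\Psi|\lessapprox\sqrt R\,(|I|/R)^{1/8}\qquad\text{for all intervals }I\subset[0,8R)\text{ and }1\leq q\leq3p.
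\end{equation}
By summation by parts, the same bound holds for weighted sums, multiplied by the supremum plus the total variation of the weight. In particular $|\Phi_{q,m}|\lessapprox1$ on $\Omega$ for $1\leq q\leq 3p$.

Let $k,k_0\in[R,4R]$ with $|k-k_0|\leq\delta R$. Expanding the weight and applying \eqref{eq:holder} between $k$ and $k_0$, we get for $\x\in\Omega$ and $1\leq q\leq 3p$
\begin{equation}\label{eq:time}
\Phi_{q,m}(\x,k_0)=\sum_{m'=0}^m\binom m{m'}\Big(\frac{k-k_0}R\Big)^{m-m'}\Phi_{q,m'}(\x,k)+O(j^2\delta^{m+1/8}).
\end{equation}

Set $\varepsilon_1=R^{-1/10}$ and $\varepsilon_{q+1}=\varepsilon_q^{1/27}$. Let $Z_q$ be the set of pairs $(\x,k)\in\Omega\times(R,4R)$ such that
\[
|\Phi_{q,m}(\x,k)|\leq\varepsilon_q\qquad\text{for }q-1\leq m\leq2q-1.
\]
If $\x\in B_j\cap\Omega$, then $(\x,k)\in Z_1$ for some $k$. If $(\x,k)\in Z_q$, then \eqref{eq:time} gives
\begin{equation}\label{eq:flat}
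|\Phi_{q,m}(\x,k_0)|\lessapprox\varepsilon_q+\delta^{\,m-q+9/8}\qquad\text{for }q\leq m\leq2q-1.
\end{equation}

\subsection{Stationary points are flat}

\begin{lemma}\label{le:sard}
For $1\leq q<3p$, the set of $\x$ such that $(\x,k)\in Z_q\setminus Z_{q+1}$ for some $k$ has measure $\lessapprox\varepsilon_{q+1}$.
\end{lemma}

\begin{proof}
For such a pair, $|\Phi_{q+1,m'}(\x,k)|>\varepsilon_{q+1}$ for some $m'$ with $q\leq m'\leq2q+1$. Write $m'=m+r$, with $q\leq m\leq2q-1$ and $r\in\{0,1,2\}$.

Let $\delta=\varepsilon_q^{8/9}$. Fix a set of $O(1/\delta)$ integers in $[R,4R]$ which is $\delta R$-dense, and choose $k_0$ in it with $|k-k_0|\leq\delta R$. Put $H=\Phi_{q,m}(\cdot,k_0)$ and $D=D^{k_0}_r$. By \eqref{eq:flat}, $|H(\x)|\leq\varepsilon':=Cj^2\varepsilon_q$. By \eqref{eq:der} and \eqref{eq:time},
\[
DH(\x)=\Phi_{q+1,m'}(\x,k)+O(j^2\delta),\qquad\text{so}\qquad|DH(\x)|\geq\varepsilon_{q+1}/2.
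\]
Let $\Theta$ be the truncation of the identity of $\R$ to $[-\varepsilon',\varepsilon']$. Integrating by parts, and using \eqref{eq:der} and \eqref{eq:L2}, we have
\[
\int_{\{|H|\leq\varepsilon'\}}(DH)^2=-\int\Theta(H)\,D^2H\leq\varepsilon'\|D^2H\|_1=O(\varepsilon').
\]
So, for given $k_0,m,r$, the possible points $\x$ have measure $\lessapprox\varepsilon_q\varepsilon_{q+1}^{-2}$. Summing over the $O(1/\delta)$ choices gives $\varepsilon_q^{1/9}\varepsilon_{q+1}^{-2}=\varepsilon_{q+1}$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:main}}

Let $E$ be the set of $\x\in\cO$ for which there is $k$ with $(\x,k)\in Z_q$ for all $1\leq q\leq3p$. By Lemma \ref{le:sard}, it remains to prove that $\Leb(E)=O(j^{-4})$.

Write $\varepsilon=\varepsilon_{3p}=R^{-\alpha}$, so that $0<\alpha<1/10$. Put $m=4p-1$ and $\delta=\varepsilon^{1/p}$. Fix a $\delta R$-dense set of $O(1/\delta)$ integers $k_0\in[R,4R]$, and define
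\[
H_{k_0}(\x)=\frac1{\sqrt R}\sum_{0\leq h<k_0}\Big(\frac{h-k_0}R\Big)^mg(T^h\x).
\]
This is a linear combination of the $\Phi_{q,m}(\x,k_0)$ with $2p\leq q\leq3p$. For these $q$ we have $q\leq m\leq2q-1$ and $m-q+9/8\geq p$. By \eqref{eq:flat}, every point of $E$ satisfies $|H_{k_0}|\lessapprox\varepsilon$ for some $k_0$.

Let $L=2^N$ be the power of $2$ in $(\varepsilon R/2,\varepsilon R]$, and let $\x\in\Omega$ and $0\leq s<L$. Replacing $\x$ by $T^s\x$ has three effects on $H_{k_0}$:
\begin{itemize}
\item the weight changes by a function whose supremum and total variation are $O(\varepsilon)$;
\item $s$ terms are added at the end, where the weight is $O(\varepsilon)$;
\item the first $s$ terms are removed, and there the weight is $(-k_0/R)^m+O(\varepsilon)$.
\end{itemize}
By \eqref{eq:holder} and summation by parts,
\[
H_{k_0}(T^s\x)=H_{k_0}(\x)-\Big(\frac{-k_0}R\Big)^m\frac{S_sg(\x)}{\sqrt R}+O(j^2\varepsilon).
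\]
Consequently, if $\x\in\Omega$ and $T^s\x\in E$, then $|S_sg(\x)-t|\lessapprox\varepsilon\sqrt R$ for one of $O(1/\delta)$ numbers $t$. These numbers depend on $\x$ but not on $s$.

We apply Theorem \ref{th:level} with $\gamma=\alpha/2$. For large $j$, $L^{(1-\gamma)/2}\geq R^{1/2-3\alpha/4}$, which is much larger than $j^2\varepsilon\sqrt R$. Also $L^{-\beta\gamma}\leq\varepsilon^{\beta/4}$. Since $T$ preserves $\cO$ and the Lebesgue measure,
\[
\Leb(E)=\frac1L\sum_{0\leq s<L}\Leb\{\x\in\cO:T^s\x\in E\}\leq\Leb(\T^d\setminus\Omega)+N^{-4}+O(\varepsilon^{\beta/4-1/p}).
\]
Here $N$ is comparable to $j$, and the last term is a negative power of $R$ because $p>8/\beta$. Hence $\Leb(E)=O(j^{-4})$. \qed

\section{Proof of Theorem \ref{th:2}}\label{s:6}

Reversing time if necessary, we assume $w_0>0$. We use the cross-section constructed in \cite[\S6]{Rav}. It is a torus $\T^d\subset M$, on which the nilflow $\{\varphi_t\}$ has constant return time $1/w_0$. The return map has the form \eqref{eq:T}. Its matrix $A$ depends only on the lattice, $\mathbf b$ depends smoothly on $\mathbf w$, and $b_1=w_1/w_0$. On the section, the projection $M\to M_i$ restricts to $\pi_i$.

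For a function $f$ on $M$, put $\mathcal Rf(\x)=\int_0^{1/w_0}f(\varphi_t\x)\,dt$. The time-change given by $\tau$ is isomorphic to the suspension flow with roof $\Psi=\mathcal R\tau$. This roof is smooth, and it is real-analytic if $\tau$ is.

Let $\tau_i$ be the average of $\tau$ over the fibres of $M\to M_i$, where $M_0$ is a point. The nilflow permutes these fibres and preserves their Haar measures, so $\mathcal R\tau_i=\psi_i\circ\pi_i$. If $\Psi$ has level at most $i$, then $\mathcal R(\tau-\tau_i)=u\circ T-u$ for a smooth $u$. The formula
\[
\tilde u(\varphi_t\x)=u(\x)+\int_0^t(\tau-\tau_i)(\varphi_s\x)\,ds
\]
then defines a smooth function on $M$ with $\mathbf w\tilde u=\tau-\tau_i$. So, if $\tau$ is not smoothly cohomologous to a function on $M_i$, the level of $\Psi$ is greater than $i$. Part (a) now follows from Theorem \ref{th:1}(a).

For part (b), let $t=w_1/w_0$ vary. The image of $A-\mathrm{Id}$ is spanned by $\mathbf e_2,\dots,\mathbf e_d$. Hence, locally in $t$, we can conjugate the return map by a translation depending smoothly on $t$, so that $\mathbf b=(t,0,\dots,0)$. The roof then depends smoothly on $t$, and its level is unchanged. The claim follows from Theorem \ref{th:1} and Remark \ref{rk:par}. \qed

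\end{document}
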